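\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\bd}{\bar d}
\newcommand{\eps}{\epsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Nearly Complete Multipartite Critical Graphs\\ and Two Problems of Erd\H{o}s}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct, for every $k\ge 6$, $k$-critical graphs on $n$ vertices with
$(1-\frac{1}{k-4})\frac{n^2}{2}-O(n^{3/2})$ edges, and prove that for $k\ge 24$ this is
optimal, including the order of the error term. For all these $k$ this answers a question
that Erd\H{o}s asked in 1949. We also settle his problem on the minimum degree of critical
graphs in its two open cases: the largest possible minimum degree is $\Theta(n/\log n)$ for
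$k=4$ and $\Theta(n)$ for $k=5$. The error term uses a counting argument from the work of Alon, Moitra and Sudakov
on isolating the edges of a nearly complete graph in induced subgraphs.
\end{abstract}

\section{Introduction}

\subsection{Background}

A graph is \emph{$k$-critical} if its chromatic number is $k$ and all its proper subgraphs are
$(k-1)$-colorable. Let $f_k(n)$ be the maximum number of edges of a $k$-critical graph on $n$
vertices. The problem of estimating $f_k(n)$ was raised by Erd\H{o}s in 1949; see
\cite[Chapter 5]{JT} and \cite[Problem 917]{Bl}.

The first dense example is due to Dirac \cite{Di}. The join of two odd cycles of the same
length is $6$-critical and has more than $n^2/4$ edges. Joining more cycles gives
$(\frac12-\frac{3}{2k})n^2$ edges when $3$ divides $k$, and Erd\H{o}s \cite{Er} conjectured that
$$f_k(n)=\Big(1-\frac{1}{\lfloor k/3\rfloor}+o(1)\Big)\frac{n^2}{2}\qquad (k\ge 6).$$
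Toft \cite{To70} found $4$-critical graphs with about $n^2/16$ edges and $5$-critical graphs
with about $4n^2/31$ edges. Joins involving these show that the conjecture fails when $3$ does
not divide $k$, although their densities do not exceed $\frac12-\frac{3}{2k}$. Pegden \cite{Pe}
obtained triangle-free examples with $(\frac14-o(1))n^2$ edges for all $k\ge 6$. We also recall
a recent announcement of $12$-critical graphs with $(\frac25+o(1))n^2$ edges, for which we have
no reference.

In the other direction, Stiebitz \cite{St} proved that $f_k(n)$ is less than the number of edges
of the $(k-2)$-partite Tur\'an graph when $n$ is large. Luo, Ma and Yang \cite{LMY} lowered this
by $\frac{n^2}{36(k-1)^2}$. To the best of our knowledge, the asymptotics of $f_k(n)$ has not
been determined for any $k\ge 4$.

A companion problem concerns $\delta_k(n)$, the largest minimum degree of a $k$-critical graph
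on at most $n$ vertices. Dirac's example shows that it is linear for $k\ge 6$. Erd\H{o}s asked
whether it is linear for $k=4$, and the case $k=5$ has been open as well
\cite[Problem 1032]{Bl}. The best lower bound known to us is $\Omega(n^{1/3})$, proved in 1972
by Simonovits \cite{Si} and by Toft \cite{To72}.

A related question arises in a paper on a different subject. Alon, Moitra and Sudakov \cite{AMS}
showed that a graph can be nearly complete and still have each of its edges standing alone in
one of a small family of induced subgraphs. In their constructions the vertices are words, and
a short index names the subgraph in which a given edge is isolated. They also found the price
of such isolation. By their \emph{reconstruction principle}, an edge can be recovered from one
vertex and two positions in lists of non-neighbors, which forces $\Omega(n^{3/2})$ missing
edges. A critical graph is an object of the same kind, since each of its edges is the only
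monochromatic edge of some coloring. The new feature is that the indices must themselves be
vertices of the graph.

\subsection{Our Results}

We prove that for every fixed $k\ge 24$,
$$f_k(n)=\Big(1-\frac{1}{k-4}\Big)\frac{n^2}{2}-\Theta(n^{3/2}).$$
The lower bound holds for all $k\ge 6$. It improves the bounds above for every $k\ge 7$, and in
particular the conjectured formula fails for every $k\ge 7$. We further prove that
$$\delta_4(n)=\Theta(n/\log n)\qquad\mbox{and}\qquad \delta_5(n)=\Theta(n).$$

The number $k-4$ arises as follows. Of the $k-1$ available colors, we give one to each part of a
complete multipartite graph and keep three in reserve. With three spare colors, $O(\sqrt n)$
index vertices can isolate any edge. One might hope to manage with two by making each pair of
parts a graph in the style of \cite{AMS}. We show by a dimension argument that no nearly
complete graph allows this, which gives the main term. The reconstruction principle then gives
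the error term. Thus we take from \cite{AMS} the counting argument
that limits isolation. Their
geometric graphs are not needed as an ingredient.

Several other ideas are borrowed. Singling out a vertex of an independent set by its
coordinates goes back to Lov\'asz \cite{Lo73}. Private neighbors attached to a complete
bipartite graph come from Toft's $4$-critical graph. Linear algebra was applied to critical
structures in \cite{Lo76,GM}, and the greedy clique in Section 3.2 is that of \cite{Fa}. The
bound on $\delta_4(n)$ in Section 4.3 combines the reduction of dense $3$-coloring to $2$-SAT
\cite{Ed} with the propagation procedure of \cite{EIS}.

Section 2 contains the dense construction and Section 3 the matching upper bound. The minimum
degree is treated in Section 4, and Section 5 lists what remains open. Implied constants depend
only on $k$.

\section{Constructions}

\subsection{Isolating Edges}

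Say that a coloring with $k-1$ colors \emph{isolates} an edge if this is its only monochromatic
edge. If $G$ is not $(k-1)$-colorable, then it has a $k$-critical subgraph, and every such
subgraph contains all the edges of $G$ that can be isolated. Conversely, in a $k$-critical graph
every edge $xy$ is isolated by some coloring. In this coloring $x$ has a neighbor of every color
other than its own, since otherwise recoloring $x$ would give a proper coloring.

We describe our graphs by means of lists. To enforce the lists, add a clique of $k-1$
\emph{palette} vertices, one for each color, and join every other vertex to the palette vertices
of the colors not in its list. Up to renaming colors, the proper colorings of the resulting
graph are the proper colorings from the lists.

\subsection{A Construction with Three Spare Colors}

Let $k\ge 6$ and $q=k-4$. The colors are $1,\dots,q$ and $\alpha,\beta,\gamma$. Start with the
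complete $q$-partite graph whose parts $V_1,\dots,V_q$ are copies of the grid $[p]^2$. The
vertices of $V_i$ have the list $\{i,\alpha,\beta,\gamma\}$.

Take Boolean variables $P_i$, $R_{i,r}$ and $C_{i,s}$, for $i\in[q]$ and $r,s\in[p]$, and
consider the following condition:
\begin{quote}
At least two of the $P_i$ are true. If $P_i$ is true, then some $R_{i,r}$ and some $C_{i,s}$
are true.
\end{quote}
This is a conjunction of clauses of total length $O(p)$. Splitting long clauses in the usual
way, with $O(p)$ auxiliary variables, we express it by $O(p)$ clauses of size at most three.
Represent each variable by a vertex with the list $\{\beta,\gamma\}$, where $\beta$ means true.

\begin{claim}\label{c:clause}
For each clause we can add at most four vertices so that a coloring of the variables extends
to them if and only if it satisfies the clause.
\end{claim}

\begin{proof}
Let the clause involve $u_1,\dots,u_h$, where $h\le3$, and let $a_t\in\{\beta,\gamma\}$ be the
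color of $u_t$ that makes its literal false. Put $(b_1,b_2,b_3)=(1,2,\alpha)$. Add vertices
$w_t$ with lists $\{a_t,b_t\}$ and a vertex $w$ with list $\{b_1,\dots,b_h\}$, and join $w_t$ to
$u_t$ and to $w$. If all literals are false, then each $w_t$ has color $b_t$ and no color
is left for $w$. If literal $t$ is true, color $w_t$ by $a_t$, $w$ by $b_t$, and every other
$w_{t'}$ by $b_{t'}$.
\end{proof}

Next we add the index vertices. For each $i$ fix a color $i'\in[q]\setminus\{i\}$. An
\emph{index} for $V_i$, with variable $u$ and color $a\in\{i,\beta,\gamma\}$, is a vertex $g$
with list $\{a,i'\}$, together with a helper vertex with list $\{\beta,i'\}$ adjacent to $u$ and
$g$. If $u$ is true then $g$ must have color $a$. If $u$ is false then $g$ may have color $i'$.

Join all the vertices of row $r$ of $V_i$ to an index with variable $R_{i,r}$ and color $i$.
Join all the vertices of column $s$ of $V_i$ to two indices with variable $C_{i,s}$, one with
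color $\beta$ and one with color $\gamma$. Together with the palette, this defines a graph $G$
on $qp^2+O(p)$ vertices.

\begin{lemma}
$G$ is not $(k-1)$-colorable, and every edge between two of the parts can be isolated.
\end{lemma}

\begin{proof}
A proper coloring satisfies the condition above, by Claim \ref{c:clause}. If $P_i$, $R_{i,r}$
and $C_{i,s}$ are true, then the vertex $(r,s)$ of $V_i$ has neighbors of colors
$i,\beta,\gamma$, so its color is $\alpha$. This happens in two different parts, which gives a
monochromatic edge.

Now let $x\in V_i$ and $y\in V_j$, with $i\ne j$. Among the original variables, make true
exactly $P_i$, $P_j$ and the row and column variables of $x$ and $y$. Extend this to the
auxiliary variables and the clauses. Give each index with a true variable its color $a$, and
each other index for $V_l$ the color $l'$. Color $x$ and $y$ by $\alpha$, the rest of the row of
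$x$ by $\beta$, the rest of the row of $y$ by $\gamma$, and every remaining vertex of each $V_l$
by $l$.

The only monochromatic edge between parts is $xy$. The color $l'$ does not occur in $V_l$. The
row index of $x$ has color $i$ and sees only $\alpha$ and $\beta$ in $V_i$, while its column
indices have colors $\beta,\gamma$ and see only $\alpha$ and $i$ there. The indices of $y$ are
checked in the same way.
\end{proof}

Hence $G$ has a $k$-critical subgraph with at least $\binom q2p^4$ edges. Given a large $n$,
choose $p=\sqrt{n/q}-O(1)$ so that $G$ has at most $n-k-1$ vertices. To reach exactly $n$
vertices we use two classical facts, valid for $k\ge4$ (see \cite{JT}). There are $k$-critical
graphs of every order at least $k+2$. The Haj\'os join of $k$-critical graphs with $n_1,n_2$
vertices and $e_1,e_2$ edges is $k$-critical, with $n_1+n_2-1$ vertices and $e_1+e_2-1$ edges.
This gives the lower bound.

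\begin{theorem}\label{t:lower}
For every fixed $k\ge 6$, $\;f_k(n)\ge \big(1-\frac1{k-4}\big)\frac{n^2}{2}-O(n^{3/2})$.
\end{theorem}

\section{Limits}

Fix $k\ge 24$ and put $q=k-4\ge 20$. Let $\eps\in(0,1]$ be a small constant, and suppose for a
contradiction that $G=(V,E)$ is $k$-critical, that $n=|V|$ is large, and that
$|E|\ge(1-\frac1q)\frac{n^2}{2}-\eps n^{3/2}$. Write $\bd(v)=n-d(v)$ for the number of
non-neighbors of $v$, including $v$ itself. Then
\begin{equation}\label{e:budget}
\sum_{v\in V}\bd(v)\le \frac{n^2}{q}+2\eps n^{3/2}.
\end{equation}
The implied constants in this section do not depend on $\eps$.

\subsection{A Dimension Argument}

With two spare colors, an edge has to be isolated by a $2$-coloring of an induced subgraph. The
next lemma shows that this cannot be done in a nearly complete bipartite graph with few indices.

\begin{lemma}\label{l:dim}
Let $H$ be a bipartite graph with sides $X$ and $Y$. Let $\cS$ be a family of at most $|X|$
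subsets of $X$, and $\cT$ a family of at most $|Y|$ subsets of $Y$. Suppose that for every edge
$xy$ there are $S\in\cS$, $T\in\cT$ and a $2$-coloring of $S\cup T$ for which $xy$ is the only
monochromatic edge of $H[S\cup T]$. Then at least $(|X|-|\cS|)(|Y|-|\cT|)$ pairs in $X\times Y$
are non-edges.
\end{lemma}

\begin{proof}
Let $A\subseteq\mathbb R^X$ be the space of vectors with sum zero on every $S\in\cS$, and define
$B\subseteq\mathbb R^Y$ from $\cT$ in the same way. The space $A\otimes B$ of $X\times Y$
matrices has dimension at least $(|X|-|\cS|)(|Y|-|\cT|)$. If there are fewer non-edges than
this, then some nonzero $F\in A\otimes B$ vanishes on all of them.

Take an edge $xy$ with $F(x,y)\neq0$, and let $f:S\cup T\to\{1,-1\}$ be the corresponding
coloring. Then
$$\sum_{s\in S,\,t\in T}F(s,t)\big(f(s)+f(t)\big)
=\sum_{s\in S}f(s)\sum_{t\in T}F(s,t)+\sum_{t\in T}f(t)\sum_{s\in S}F(s,t)=0.$$
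But the only nonzero term on the left is $\pm2F(x,y)$, a contradiction.
\end{proof}

\begin{lemma}\label{l:clique}
$G$ has no clique $Q=\{v_1,\dots,v_{q+1}\}$ with $\sum_i\bd(v_i)\le(1+\frac3q)n$.
\end{lemma}

\begin{proof}
Suppose that $Q$ is such a clique. Delete one vertex outside $Q$ and partition the others into
independent sets $C_1,\dots,C_{q+3}$, with $v_i\in C_i$ for $i\le q+1$. Put
$z=|C_{q+2}|+|C_{q+3}|$. For $i\le q+1$, let $b_i=\bd(v_i)-|C_i|$ be the number of non-neighbors
of $v_i$ outside $C_i$. Let $U_i$ be the set of vertices of $C_i\setminus\{v_i\}$ that are
adjacent to all of $Q\setminus\{v_i\}$, and put $t_i=\max(0,|U_i|-b_i)$.

We first show that for $i\ne j$ at least $t_it_j$ pairs in $U_i\times U_j$ are non-edges. We may
assume that $t_i,t_j>0$. Take a coloring that isolates an edge $xy$ with $x\in U_i$, $y\in U_j$.
Name the colors so that $v_l$ has color $l$, and call the other two $\alpha$ and $\beta$. The
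colors on $U_i$ lie in $\{i,\alpha,\beta\}$, and those on $U_j$ in $\{j,\alpha,\beta\}$. So the
common color of $x$ and $y$ is $\alpha$ or $\beta$.

Consequently $x$ has a neighbor $g$ of color $i$. It lies outside $C_i$ and is not adjacent to
$v_i$, so it is one of $b_i$ fixed vertices. Likewise $y$ has a neighbor $h$ of color $j$, which
is one of $b_j$ fixed vertices. The sets $S=N(g)\cap U_i$ and $T=N(h)\cap U_j$ contain $x$ and
$y$, and use only the colors $\alpha,\beta$. Lemma \ref{l:dim} therefore gives the required
non-edges.

Put $\tau=\sum_{i\le q+1}t_i$ and $\rho=\sum_{i\le q+1}(|C_i|-t_i)$, so that
$\tau+\rho+z=n-1$. Counting ordered non-adjacent pairs gives
\begin{equation}\label{e:pairs}
\sum_{v}\bd(v)\ \ge\ \sum_{i\le q+3}|C_i|^2+2\sum_{i<j\le q+1}t_it_j
\ \ge\ \tau^2+\frac{\rho^2}{q+1}+\frac{z^2}{2},
\end{equation}
where we used $|C_i|^2\ge t_i^2+(|C_i|-t_i)^2$.

The assumption on $Q$ gives $\sum b_i\le 3n/q+z+1$. Also
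$\sum|U_i|\ge n-z-\sum b_i-O(1)$. Hence $\tau\ge n-6n/q-3z-O(1)$, and so
$$2\tau+\rho+4z\ge 2\Big(1-\frac3q\Big)n-O(1).$$
By Cauchy--Schwarz, $(2\tau+\rho+4z)^2$ is at most $4+(q+1)+32$ times the right side of
(\ref{e:pairs}). Thus
$$\sum_v\bd(v)\ge\frac{4(q-3)^2}{q^2(q+37)}\,n^2-O(n).$$
Since $4(q-3)^2>q(q+37)$ for $q\ge20$, this contradicts (\ref{e:budget}).
\end{proof}

\subsection{Stability}

We now deduce that $G$ is close to a complete $q$-partite graph. Put $\eta=\frac1{4q^2}$, and
let $B$ be the set of vertices with $\bd(v)>(\frac1q+\eta)n$.

\begin{claim}\label{c:B}
$|B|=O(\eps\sqrt n)$.
\end{claim}

\begin{proof}
Let $L$ be the set of vertices with $\bd(v)>\frac{5n}{2q}$. Build a clique greedily, choosing
$v_i$ with the smallest value of $\bd$ among the vertices outside $L$ that are adjacent to
$v_1,\dots,v_{i-1}$. Let $m_i=\bd(v_i)$, and let $W_i$ be the set of vertices outside $L$ that
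are adjacent to $v_1,\dots,v_{i-1}$ but not to $v_i$. Then $m_1\le m_2\le\cdots$, and
$|W_i|\le m_i\le\bd(v)$ for all $v\in W_i$.

Suppose that the process reaches $v_{q+1}$. We claim that $m_1+\dots+m_q\le n+o(n)$, and may
assume that this sum is at least $n$. Every vertex outside $W_1\cup\dots\cup W_{q-1}$ has
$\bd(v)\ge m_q$. Put $x_i=|W_i|$ for $i<q$ and $x_q=n-\sum_{i<q}x_i$, and then move any excess
of $x_q$ over $m_q$ to smaller indices. We obtain numbers $x_i\in[0,m_i]$ with sum $n$ and
$$\sum_v\bd(v)\ge\sum_{i\le q}x_im_i=\sum_{i\le q}x_i^2+\sum_{i\le q}x_i(m_i-x_i).$$
By (\ref{e:budget}), each $x_i$ is $n/q+o(n)$, and then each $m_i-x_i$ is $o(n)$, as claimed.
Since $m_{q+1}\le\frac{5n}{2q}$, this contradicts Lemma \ref{l:clique}.

So the process stops after at most $q$ steps, and the sets $W_1,\dots,W_q$ (some possibly empty)
partition $V\setminus L$. Put $\ell=|L|$. Using
$\sum|W_i|^2\ge\frac{n^2-2n\ell}{q}+\sum(|W_i|-\frac{n-\ell}{q})^2$ in (\ref{e:budget}), we get
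$$\frac{n\ell}{2q}+\sum_i\Big(|W_i|-\frac{n-\ell}{q}\Big)^2
+\sum_i\sum_{v\in W_i}\big(\bd(v)-|W_i|\big)\le2\eps n^{3/2}.$$
All terms are nonnegative. Hence $\ell=O(\eps\sqrt n)$ and $|W_i|=n/q+o(n)$. Each vertex of
$B\setminus L$ then contributes at least $\eta n/2$ to the last sum, and the claim follows.
\end{proof}

The theorem of Andr\'asfai, Erd\H{o}s and S\'os \cite{AES} states that a $K_{q+1}$-free graph on
$n'$ vertices with minimum degree greater than $\frac{3q-4}{3q-1}n'$ is $q$-partite. The graph
$G-B$ is $K_{q+1}$-free by Lemma \ref{l:clique}, as $(q+1)(\frac1q+\eta)\le1+\frac3q$. It
satisfies the degree condition because $\frac1q+\eta<\frac{3}{3q-1}$. Let $V_1,\dots,V_q$ be its
parts.

For $v\in V_i$, call the non-neighbors of $v$ in $V\setminus V_i$ its \emph{outer
non-neighbors}, and let $b(v)$ be their number. By (\ref{e:budget}),
$$\sum_i|V_i|^2+\sum_{v\notin B}b(v)\le \frac{n^2}{q}+2\eps n^{3/2}.$$
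Together with Claim \ref{c:B}, this gives $|V_i|=n/q+o(n)$ and $\sum b(v)=O(\eps n^{3/2})$. Call
$v\notin B$ \emph{typical} if $b(v)\le\mu$, where $\mu=K\eps\sqrt n$. By Markov's inequality we
can choose $K=K(q)$ so that each part contains at least $\frac n{2q}$ typical vertices.

\subsection{Reconstructing an Edge}

Choose greedily a clique of typical vertices $v_i\in V_i$, $i\in[q]$. Let $X$ be the set of
typical vertices of $V_1\setminus\{v_1\}$ adjacent to all $v_i$ with $i\ne1$. Let $Y$ be the set
of typical vertices of $V_2\setminus\{v_2\}$ adjacent to all $v_i$ with $i\neq2$. Both sets have
size at least $\frac{n}{3q}$, so
\begin{equation}\label{e:many}
e(X,Y)\ge|X|(|Y|-\mu)\ge\frac{n^2}{10q^2}.
\end{equation}
Following \cite{AMS}, we bound the same quantity from above by describing each edge with one
vertex and two positions in short lists. Fix an ordering of $V$.

\begin{lemma}\label{l:recon}
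$e(X,Y)\le 6n\mu^2$.
\end{lemma}

\begin{proof}
Take a coloring that isolates an edge $xy$ with $x\in X$, $y\in Y$, and name the colors so that
$v_i$ has color $i$. There are three spare colors. The only other color possible on $X$ is $1$,
and the only other color possible on $Y$ is $2$. So $x$ and $y$ share a spare color $\alpha$.

Let $g$ be a neighbor of $x$ of color $1$, and $h$ a neighbor of $y$ of color $2$. They are outer
non-neighbors of $v_1$ and $v_2$ respectively, so there are at most $\mu$ possibilities for each.
Put
$$S=X\cap N(g)\cap N(y),\qquad T=Y\cap N(h)\cap N(x).$$
Then $x\in S$ and $y\in T$, and all other vertices of $S\cup T$ have one of the two remaining
spare colors.

If $|T|\le2\mu+1$, describe the edge by $x$, $h$ and the position of $y$ in $T$. At most
$n\mu(2\mu+1)$ edges are described in this way.

Otherwise one of the two colors, say $\gamma$, appears on more than $\mu$ vertices of
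$T\setminus\{y\}$. Every vertex of $X$ is typical, so it is adjacent to one of them and does not
have color $\gamma$. Thus all of $S\setminus\{x\}$ has the last spare color $\beta$. If
$S=\{x\}$, the edge is determined by $y$ and $g$. If not, let $x'$ be the first vertex of
$S\setminus\{x\}$, which is the first or the second vertex of $S$. Let $g'$ be a neighbor of $x$
of color $\beta$. Then $g'$ is an outer non-neighbor of $x'$, and $x$ is the only vertex of $S$
adjacent to $g'$. So the edge can be recovered from $y$, $g$, one bit specifying $x'$, and the
position of $g'$ among the outer non-neighbors of $x'$.

This accounts for at most $n\mu(1+2\mu)$ further edges. Since $\mu\ge1$ for large $n$, the lemma
follows.
\end{proof}

Comparing Lemma \ref{l:recon} with (\ref{e:many}) gives $60q^2K^2\eps^2\ge1$, which is false for
small $\eps$. With Theorem \ref{t:lower}, this completes the proof of our main result.

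\begin{theorem}\label{t:main}
For every fixed $k\ge24$, $\;f_k(n)=\big(1-\frac1{k-4}\big)\frac{n^2}{2}-\Theta(n^{3/2})$.
\end{theorem}

\section{Applications to the Minimum Degree}

Suppose that $G$ is not $(k-1)$-colorable and that every vertex, including those of the palette,
lies on at least $d\ge1$ edges that can be isolated. Then any $k$-critical subgraph of $G$ is
spanning and has minimum degree at least $d$.

The graph of Section 2 does not have this property for large $d$, because its auxiliary
vertices have few neighbors. We therefore use a design that resembles the shared channel scheme of \cite{AMS}. Two
gadgets each select one of $N$ stations, and the $N^2$ pairs of stations are divided among
several channels. Every pair causes a conflict in its channel. The channels are arranged so that
the vertices of the gadgets themselves take part in many of these conflicts.

\subsection{Five-Critical Graphs}

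The colors are $*$ and the elements of $\Z_3$, and block indices are also taken modulo $3$. Let
$m$ be odd, and let $P$ be a path made of three consecutive blocks $P_1,P_2,P_3$ of $m$ vertices
each. Its two ends have the list $\{1,2\}$ and its other vertices have the list $\Z_3$. A vertex
of $P_i$ is \emph{lit} if it has color $i+1$.

\begin{claim}\label{c:lit}
Every proper coloring of $P$ has a lit vertex, and each $s\in P$ is the only lit vertex in some
proper coloring.
\end{claim}

\begin{proof}
If no vertex is lit, then $P_i$ alternates between $i$ and $i-1$. Going along the path, we see
that each $P_i$ begins and ends with color $i$, which is not allowed at the last vertex. For the
second assertion, color the vertices before $s$ in this way. Color the vertices after $s$ by the
opposite pattern, in which $P_i$ begins and ends with $i-1$. If $s\in P_i$, its neighbors then
have colors in $\{i,i-1\}$, so $s$ can be lit.
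\end{proof}

Take two copies $P,P'$. For every vertex $s$ in block $i$ of either copy, add a \emph{receiver}
$w(s)$ with list $\{i+1,*\}$, adjacent to $s$, and a \emph{probe} $z(s)$ adjacent to $w(s)$. The
three channels are as follows.
\begin{itemize}
\item For $s'\in P'_i$, the probe $z(s')$ has list $\{i+1,*\}$ and is joined to all of $P_i$.
\item For $s\in P_i$, the probe $z(s)$ has list $\{i+2,*\}$ and is joined to all of $P'_{i+1}$.
\item For $s\in P_i$ and $s'\in P'_{i-1}$, the receivers $w(s)$ and $w(s')$ are adjacent.
\end{itemize}
With the palette there are $18m+4$ vertices.

If $s$ is lit, then $w(s)$ must have color $*$ and $z(s)$ must have its color from $\Z_3$. So if
$s\in P_i$ and $s'\in P'_j$ are lit, then the edge $sz(s')$, $s'z(s)$ or $w(s)w(s')$ is
monochromatic, according as $j=i$, $j=i+1$ or $j=i-1$. By Claim \ref{c:lit} the graph is not
$4$-colorable.

Now light only $s$ and $s'$. Give all other receivers their colors from $\Z_3$, and all other
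probes the color $*$. This coloring isolates the edge just named. Every vertex outside the
palette lies on $m$ such edges.

It remains to treat the palette. When $j=i-1$, recolor $w(s)$ by $i-1$ and $z(s)$ by $*$. The
neighbors of $w(s)$ outside the palette have colors $i+1$, $i$ and $*$, so this isolates the edge
from $w(s)$ to the palette vertex $i-1$. Finally, take the coloring of $P$ that lights only $s$,
recolor $s$ by $*$, and color $P'$ properly. Use $*$ on the receivers of $P'$ and on the probes
$z(t)$ with $t\in P$, and use the colors from $\Z_3$ on the other receivers and probes. This
isolates the edge from $s$ to the palette vertex $*$.

\begin{theorem}
For every odd $m$ there is a $5$-critical graph on $18m+4$ vertices with minimum degree at least
$m$. In particular $\delta_5(n)=\Theta(n)$.
\end{theorem}

\subsection{Four-Critical Graphs}

Here the colors are the elements of $\Z_3$, and the path is replaced by a tree. Let $L$ be large
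and $N=2^{L+2}$. A \emph{selector} of sign $\theta\in\{1,-1\}$ consists of two rooted trees, its
\emph{halves}, with levels $0,\dots,L+2$. Every vertex has a \emph{default} color, and lists are
$\Z_3$ unless stated otherwise.
\begin{itemize}
\item The two roots are adjacent, and both have default $0$.
\item A vertex of default $a$ on a level $t\le L+1$, $t\neq L$, has two children, of defaults
$a+1$ and $a-1$.
\item A vertex of default $a$ on level $L$ has one child, of default $a+\theta$, and has the list
$\{a,a+\theta\}$.
\item The $N$ vertices on level $L+2$ are the \emph{stations}. A station of default $a$ is the
first of a path of three \emph{receivers}, of defaults $a,a+\theta,a+2\theta$. A receiver of
default $b$ has the list $\{b,b+\theta\}$.
\end{itemize}
The \emph{route} of a station $\sigma$ is the path from the root of its half to its last
receiver. In the \emph{standard coloring} of $\sigma$, the vertices off the route have their
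default colors, each vertex on the route has the default color of its successor, and the last
receiver has its non-default color. This coloring is proper.

\begin{claim}\label{c:route}
Every proper coloring of a selector agrees with the standard coloring of some station along the
route of that station.
\end{claim}

\begin{proof}
One of the roots does not have its default color. A vertex with a non-default color, other than
a last receiver, has the default color of one of its successors. That successor has a
non-default color in turn, and we continue from it.
\end{proof}

For each half, each level $t\le L+1$ and each color $a$, define a \emph{group} of default $a$. It
consists of the vertices of default $a$ on level $t$ of this half, together with the vertices of
default $a$ on level $L+1$ of the other half. There are $6(L+2)$ groups, they cover levels
$0,\dots,L+1$, and a route meets each group at most once. On level $L$ of a half, each default
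occurs at least $(2^L-2)/3\ge N/16$ times, and the same holds on level $L+1$. So each group has
at least $N/16$ vertices. Call a station \emph{neutral} if its default is that of its parent plus
$\theta$. Exactly half of the stations are neutral.

Take one selector of each sign, and put $d=\lfloor N/(12(L+2))\rfloor$. For every group $\Gamma$,
of default $a$ in the selector of sign $\theta$, add $d$ \emph{probes} with the list
$\{a+1,a-1\}$. Join each of them to all of $\Gamma$, and to the receiver of default $a$ of one
non-neutral station of the other selector. By the choice of $d$, we can use different stations
for different probes.

Consider a pair of stations, one from each selector. It \emph{blocks} a probe of $\Gamma$ if one
of the two is the station of this probe and the standard coloring of the other gives a vertex of
$\Gamma$ the color $a+\theta$. In that case the probe also sees $a-\theta$ on its receiver, so it
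cannot be colored. Under the two standard colorings, a probe that is not blocked sees at most one
color of its list, and so can be colored properly. Call the pair \emph{free} if it blocks no
probe.

\begin{claim}\label{c:free}
Every station lies in at least $N/8$ free pairs.
\end{claim}

\begin{proof}
Neutral stations have no probes. So a station without a probe forms a free pair with every
neutral station of the other selector. Suppose that it has a probe, with group $\Gamma$ of
default $a$. In one half of the other selector, $\Gamma$ lies entirely on level $L+1$. At least
$N/8$ neutral stations of that half have parents of default different from $a$, and their routes
miss $\Gamma$.
\end{proof}

Assign a channel $c\in\Z_3$ to every free pair. Join the receiver of default $c-1$ of its
positive station to the receiver of default $c+1$ of its negative station. Both have $c$ as their
non-default color. Choose the channels independently at random. By Claim \ref{c:free} and the
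Chernoff bound, there is a choice for which every receiver lies on at least $N/50\ge d$ channel
edges. Fix such a choice and add the palette. The resulting graph $G$ has $\Theta(N)$ vertices.

\begin{lemma}
$G$ is not $3$-colorable, and every vertex lies on at least $d$ edges that can be isolated.
\end{lemma}

\begin{proof}
By Claim \ref{c:route}, a proper coloring would follow the standard colorings along two routes.
The corresponding pair of stations either blocks a probe or has a monochromatic channel edge.

Under two standard colorings, a channel edge is monochromatic only if it joins receivers of the
two selected stations. So the standard colorings of a free pair, extended to the probes, isolate
its channel edge. This takes care of the receivers.

Let $z$ be a probe of a group $\Gamma$ of default $a$ and sign $\theta$, and let $v\in\Gamma$.
Descend from $v$, always to the child whose default is larger by $\theta$. We arrive at a neutral
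station whose standard coloring gives $v$ the color $a+\theta$. Pair it with the station of $z$.
This pair blocks $z$ and no other probe, and it has no channel edge. Coloring $z$ by $a+\theta$
isolates $zv$. This gives $d$ edges at every vertex on levels $0,\dots,L+1$, and at least
$N/16\ge d$ edges at every probe.

Finally, let $v$ be a vertex of default $a$ on level $L$ of the selector of sign $\theta$. Color
its ancestors as in the standard coloring of a station below it, color $v$ by $a-\theta$, and use
default colors on the rest of this selector. On the other selector use the standard coloring of a
neutral station. No channel edge is monochromatic. The receiver of every probe has its default
color, so all probes can be colored. The only monochromatic edge joins $v$ to the palette vertex
$a-\theta$. Every palette vertex lies on at least $N/16$ such edges.
\end{proof}

Taking $L$ as large as the number of vertices permits, we obtain the following.

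\begin{theorem}\label{t:four}
$\delta_4(n)=\Omega(n/\log n)$.
\end{theorem}

\subsection{The Logarithm is Necessary}

We show that a $4$-critical graph of large minimum degree has few edges. The reason is that its
isolating colorings fall into few classes, and each class accounts for only $O(n)$ edges.

\begin{lemma}\label{l:core}
Let $G$ be a graph on $n$ vertices with lists of size one or two, from which it cannot be
properly colored. Then the same is true of a subgraph that has at most $2n$ edges and at most two
vertices with lists of size one.
\end{lemma}

\begin{proof}
Let $H$ be a minimal induced subgraph that cannot be colored. Choose a vertex $s$ of $H$, with a
list of size one if possible. For each color in its list, run the following procedure in $H$.
Give $s$ this color. As long as some uncolored vertex $v$ has a list of size two containing the
color of a colored neighbor $u$, give $v$ its other color and record the edge $uv$.

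When the procedure stops, either some edge between colored vertices is monochromatic, or some
colored vertex has an uncolored neighbor whose list consists of just its color. Indeed, otherwise
we could color the rest of $H$ by minimality and combine the two colorings. Record one such edge.

The recorded edges rule out every color for $s$, and there are at most $n$ of them per run. If
$s$ has a list of size one, there is a single run, which involves at most one other such vertex.
Otherwise $H$ has no such vertices at all.
\end{proof}

Let $G$ be $4$-critical, with $n$ vertices and minimum degree $\delta$. For an assignment
$\Lambda$ of lists contained in $\{1,2,3\}$, put $\|\Lambda\|=\sum_v|\Lambda(v)|$. Let
$E(\Lambda)$ be the set of edges $e$ such that $G-e$ has a proper coloring from these lists.

\begin{lemma}\label{l:branch}
For every $\Lambda$ there are at most four assignments $\Lambda'$, each with
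$\|\Lambda'\|\le\|\Lambda\|-\delta/2$, such that all but at most $7n$ edges of $E(\Lambda)$ lie
in one of the sets $E(\Lambda')$.
\end{lemma}

\begin{proof}
As long as there is an edge $uv$ with $\Lambda(u)=\{a\}$ and $a\in\Lambda(v)$, delete $a$ from
$\Lambda(v)$ and mark $uv$. At most $3n$ edges are marked. If $e$ is unmarked, every proper
coloring of $G-e$ from the original lists respects the reduced ones. So we are done if a list
becomes empty. Assume that none does, and from now on use the reduced lists.

Call $v$ \emph{full} if its list has size three. All neighbors of a full vertex $v$ have lists of
size at least two. Hence at most one color lies in fewer than half of these lists. Let $a_v$ be
this color, or any color if there is none.

Replace the list of each full vertex $v$ by $\{a_v\}$. As $G$ is not $3$-colorable, Lemma
\ref{l:core} gives a subgraph $H$, with at most $2n$ edges and at most two full vertices, that
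cannot be colored from the new lists. Mark the edges of $H$, and all edges of $G$ at the full
vertices of $H$. At most $7n$ edges are now marked.

Let $e\in E(\Lambda)$ be unmarked. Its coloring is proper on $H$, so it gives some full vertex $v$
of $H$ a color $a\ne a_v$. Since $e$ is not incident with $v$, no neighbor of $v$ has color $a$.
Thus $e\in E(\Lambda')$, where $\Lambda'$ is obtained from the reduced lists by deleting $a$ at
all neighbors of $v$. This deletes at least $\delta/2$ entries, and there are at most four choices
of $(v,a)$.
\end{proof}

If all lists equal $\{1,2,3\}$, then $E(\Lambda)$ is the whole edge set and $\|\Lambda\|=3n$.
Iterating Lemma \ref{l:branch}, to depth at most $6n/\delta$, gives
$$\delta n/2\le|E(G)|\le7n\cdot4^{6n/\delta+1}.$$
Hence $\delta\le(12+o(1))\,n/\log_2n$. Combining this with Theorem \ref{t:four} answers the
question of Erd\H{o}s in the negative, with the correct order of growth.

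\begin{theorem}
$\delta_4(n)=\Theta(n/\log n)$.
\end{theorem}

\section{Concluding Remarks and Open Questions}

We have determined $f_k(n)$ up to the constant in its second term for $k\ge24$, and the order of
$\delta_k(n)$ in the two cases in which it was unknown.

For $6\le k\le23$ we have only the lower bound of Theorem \ref{t:lower}. The restriction
$k\ge24$ comes from the numerical estimate in Lemma \ref{l:clique}, and we expect the formula to
hold for all $k\ge6$. At $k=6$ it would give $f_6(n)=(\frac14+o(1))n^2$, which is the one
surviving case of the conjecture of Erd\H{o}s. The difficulty for small $k$ is that a linear
number of index vertices may become affordable, since these vertices can carry many edges of
their own. For $k=4$ and $k=5$ we do not improve Toft's bounds on $f_k(n)$.

The constants in $\delta_4(n)$ and $\delta_5(n)$ are also open. In Section 4.2 each pair of
stations is used for a single edge, whereas the argument of Section 4.3 allows each class of
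colorings to serve $O(n)$ edges. It would be interesting to know whether the large induced
matchings of \cite{AMS} can exploit this slack.

\end{document}
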